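\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,xspace}
\usepackage[margin=2.5cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\triv}{\{1\}}
\newcommand{\QZ}{\mathrm{QZ}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\lnorm}{\mathcal{LN}}
\newcommand{\psn}{\mathrel{\mathrm{psn}}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\hji}{h.j.i.\@\xspace}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\grp}[1]{\langle #1 \rangle}

\begin{document}

\title{Totally disconnected locally compact groups that are not locally pro-$p$}
\author{Claude}
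\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\ms S$ be the class of nondiscrete, compactly generated, topologically simple, totally disconnected locally compact groups. We show that a group in $\ms S$ either has an open pro-$p$ subgroup, or has an infinite compact locally normal subgroup that is contracted into itself by an inner automorphism. Consequently every locally hereditarily just infinite group in $\ms S$ is locally pro-$p$ and abstractly simple, and a just infinite profinite group that is not virtually pro-$p$ is locally isomorphic to a group in $\ms S$ exactly when it is commensurable with a proper direct power of itself. We also show that every totally disconnected locally compact group with Kazhdan's property~(T) is locally prosoluble modulo a compact normal subgroup. There are applications to Howe--Moore groups and to boundary-$2$-transitive actions on trees.
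\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Write $\ms S$ for the class of totally disconnected, locally compact (\tdlc) groups that are nondiscrete, compactly generated and topologically simple. A basic problem, studied systematically since the work of Barnea--Ershov--Weigel \cite{BEW}, is to decide which profinite groups occur as open subgroups of groups in $\ms S$, and how they relate to the global properties of those groups. Uncountably many local isomorphism types occur \cite{Unc}, so one looks for structural restrictions rather than a list.

\begin{defn}
An infinite profinite group is \textbf{just infinite} if its nontrivial closed normal subgroups are all open, and \textbf{hereditarily just infinite} (\hji) if all its open subgroups are just infinite.

A subgroup of a \tdlc group $G$ is \textbf{locally normal} if its normalizer is open. Identify two closed locally normal subgroups when their intersection is open in both. The resulting classes $[K]$, ordered by inclusion, form the \textbf{structure lattice} $\lnorm(G)$, with least element $0$ and greatest element $\infty$.

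We call $G$ \textbf{locally pro-$p$}, \textbf{locally prosoluble} or \textbf{locally \hji} if it has a compact open subgroup with the given property. When no prime has been specified, ``pro-$p$'' means pro-$p$ for some prime $p$.
\end{defn}

Caprace--Reid--Willis \cite[\S1.4]{CRW2} divide $\ms S$ into five types according to the structure lattice. In two of the types there are commuting pairs of nontrivial locally normal subgroups, and these types are comparatively well understood. Much less is known about the other three. They include the locally \hji groups, where $\lnorm(G)=\{0,\infty\}$, and the hypothetical groups of \textbf{atomic type}, where $\lnorm(G)$ has a least nonzero element different from $\infty$. For instance, \cite[Table~1]{CRW2} leaves open whether a locally \hji group in $\ms S$ must be abstractly simple.

Our starting point is Reid's study \cite{ReidJI} of the groups that are locally isomorphic to a finite direct product of just infinite groups. Here too the \hji factors are what remains unexplained. If such a group is compactly generated and has trivial quasi-centre, then the intersection of its open normal subgroups is the direct product of finitely many topologically simple groups and one more factor, which is locally a product of \hji groups \cite[Theorem~1.15]{ReidJI}. The known locally \hji groups in $\ms S$ are algebraic groups over local fields, and so are locally pro-$p$. But Wilson \cite{WilLarge} constructed \hji profinite groups that are not virtually pro-$p$, and as far as we know, nothing in the literature excludes groups with these properties from being open in a group in $\ms S$.

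Finite group theory suggests that a single prime should appear. The Thompson--Wielandt theorem (see \cite{Thompson}) says that for a locally primitive action on a finite connected graph, the subgroup fixing two adjacent vertices and all their neighbours is a $p$-group. Burger--Mozes \cite[\S2.1]{BM} proved versions for topological groups acting on graphs. In a related direction, Reid \cite{ReidTrees} showed that if a closed group of tree automorphisms is $2$-transitive on the boundary and is not locally prosoluble, then half-trees have nontrivial pointwise stabilizers. These results depend on strong assumptions about a local action. We obtain dichotomies of the same kind with no such assumption.

\subsection{Main results}

The first theorem shows that if a group in $\ms S$ is not locally pro-$p$, then its locally normal subgroups are plentiful and self-similar.

\begin{thm}[See Section~\ref{sec:simple}]\label{thm:main}
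Let $G\in\ms S$ and suppose that $G$ is not locally pro-$p$. Then $G$ has an infinite compact locally normal subgroup $N$ with the following properties.
\begin{enumerate}[(i)]
\item Every nontrivial closed locally normal subgroup of $G$ contains a conjugate of $N$.
\item There is $g\in G$ such that $gNg\inv$ is a subgroup of infinite index in $N$ and $\bigcap_{n\ge0}g^nNg^{-n}=\triv$.
\end{enumerate}
In particular, $\lnorm(G)$ has no minimal nonzero element, and $G$ acts faithfully on $\lnorm(G)$.
\end{thm}

\begin{cor}[See Section~\ref{sec:simple}]\label{cor:hji}
Every group in $\ms S$ that is locally \hji or of atomic type is locally pro-$p$. Every locally \hji group in $\ms S$ is abstractly simple, and its compact open subgroups are topologically finitely generated.
\end{cor}

Outside the virtually pro-$p$ case, we can say exactly which just infinite groups arise locally in $\ms S$. Two profinite groups are \textbf{commensurable}, and two \tdlc groups are \textbf{locally isomorphic}, if they have isomorphic open subgroups.

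\begin{thm}[See Section~\ref{sec:ji}]\label{thm:ji}
Let $U$ be a just infinite profinite group that is not virtually pro-$p$. The following are equivalent:
\begin{enumerate}[(i)]
\item $U$ is locally isomorphic to a group in $\ms S$;
\item $U$ is locally isomorphic to a compactly generated \tdlc group with no compact open normal subgroup;
\item $U$ is commensurable with $U^d$ for some $d\ge2$.
\end{enumerate}
\end{thm}

No \hji group satisfies (iii). Thus if a compactly generated locally \hji group is not locally pro-$p$, it has a compact open normal subgroup. In particular, the hypothetical compactly generated groups of mysterious type considered in \cite[Theorem~1.12]{ReidJI} would have to be locally pro-$p$. The example $\mathrm{PSL}_2(\mathbb Z_p)\le\mathrm{PSL}_2(\mathbb Q_p)$ shows that virtually pro-$p$ groups must be excluded from Theorem~\ref{thm:ji}.

The next theorem needs neither simplicity nor compact generation.

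\begin{defn}
Let a \tdlc group $G$ act on a set $X$ with open point stabilizers. A subset $A$ is \textbf{commensurated} if $A\triangle gA$ is finite for all $g\in G$. The group $G$ has \textbf{property~FW} if $|A\triangle gA|$ is a bounded function of $g$ for all such $X$ and $A$.
\end{defn}

Property~FW is equivalent to the fixed point property for continuous actions on CAT(0) cube complexes, and it follows from Kazhdan's property~(T); see \cite{Cornulier}.

\begin{thm}[See Section~\ref{sec:walls}]\label{thm:T}
Let $G$ be a \tdlc group with property~FW, for example a group with property~(T). Then $G$ has a compact normal subgroup $K$ such that $G/K$ is locally prosoluble. In particular, every Kazhdan group in $\ms S$ is locally prosoluble.
\end{thm}

The subgroup $K$ is needed, because all compact groups have property~(T). The theorem also says something about discrete groups.

\begin{cor}[See Section~\ref{sec:walls}]\label{cor:discrete}
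Let $\Gamma$ be a discrete group with property~FW and let $\Lambda$ be a subgroup that is commensurate with all its conjugates. Then $\Lambda$ is commensurate with a subgroup $\Lambda'$ that induces a finite soluble group on each of its orbits in $\Gamma/\Lambda'$.
\end{cor}

In a group with the Howe--Moore property, every proper open subgroup is compact (see \cite{CDM}). The standard totally disconnected examples are simple algebraic groups over local fields and certain groups acting on trees. If the group is not locally prosoluble, the tree always exists.

\begin{thm}[See Section~\ref{sec:HM}]\label{thm:HM}
Let $G\in\ms S$ and suppose that every proper open subgroup of $G$ is compact. Then either $G$ is locally prosoluble, or $G$ is isomorphic to a closed, edge-transitive, locally primitive group of automorphisms of a locally finite tree.
\end{thm}

Finally, call a group of tree automorphisms \textbf{micro-supported} if every half-tree has nontrivial pointwise stabilizer.

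\begin{thm}[See Section~\ref{sec:trees}]\label{thm:trees}
Let $T$ be the $(d_0,d_1)$-semiregular tree, where $3\le d_0,d_1<\infty$, and let $G\le\Aut(T)$ be closed and $2$-transitive on $\partial T$. If $G$ is not micro-supported, then there is a prime $p$ such that $G$ is locally pro-$p$ and both $d_0-1$ and $d_1-1$ are powers of $p$.
\end{thm}

Together with the groups $\mathrm{PGL}_2(\bF_q(\!(t)\!))$, this shows that the $d$-regular tree has a closed boundary-$2$-transitive group that is not micro-supported if and only if $d-1$ is a prime power. It also answers a question of Reid \cite[\S1.2]{ReidTrees}, who asked whether there is such a group with local actions $\mathrm{P\Gamma L}_3(4)$ and $\mathrm{P\Gamma L}_3(5)$. The degrees in that case are $21$ and $31$, so there is none.

All the proofs rest on one fact about subnormal supplements, Proposition~\ref{prop:supp}, and none uses the classification of finite simple groups. That fact is vacuous for pro-$p$ groups. In particular, we do not decide whether every locally \hji group in $\ms S$ is algebraic. Nor do we know whether a Kazhdan group in $\ms S$ must be locally pro-$p$.

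\section{Preliminaries}

\subsection{Local structure}

The \textbf{quasi-centre} $\QZ(G)$ of a \tdlc group $G$ consists of the elements whose centralizer is open. It contains every discrete locally normal subgroup. The \textbf{core} of a subgroup is the intersection of its conjugates. A group in $\ms S$ is not compact, so its compact open subgroups have trivial core. We will use the following known results.

\begin{thm}[{\cite[\S\S1.2, 1.6, 1.8]{CRW2}; for (ii) see also \cite[Theorem~2.6]{ReidJI}}]\label{thm:CRW}
Let $G\in\ms S$.
\begin{enumerate}[(i)]
\item We have $\QZ(G)=\triv$.
\item Two closed locally normal subgroups of $G$ with trivial intersection commute.
\item If some nontrivial compact locally normal subgroup of $G$ is pro-$p$, then $G$ is locally pro-$p$.
\item If $G$ has a topologically finitely generated compact open subgroup $U$ such that $\overline{[U,U]}$ is open, then $G$ is abstractly simple.
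\end{enumerate}
\end{thm}

A profinite group $U$ with $\QZ(U)=\triv$ is an open subgroup of its \textbf{group of germs} $\ms L(U)$, a \tdlc group with trivial quasi-centre \cite[\S3]{BEW}, \cite{CDM}. Every isomorphism between compact open subgroups of $\ms L(U)$ is induced by an inner automorphism. If $G$ is locally isomorphic to $U$, there is a continuous open homomorphism $G\to\ms L(U)$ with discrete kernel.

The next statement comes from the structure theory of Wilson and Grigorchuk \cite{WilNH,Gri}.

\begin{thm}[{See \cite[Theorems~1.2 and~1.3, \S2.1, Corollaries~2.11 and~3.8]{ReidJI}}]\label{thm:wilson}
Let $U$ be a just infinite profinite group that is not virtually abelian.
\begin{enumerate}[(i)]
\item We have $\QZ(U)=\triv$, and $\lnorm(U)$ is a Boolean algebra. Closed locally normal representatives of finitely many pairwise disjoint elements generate their direct product, which represents the join.
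\item Each open subgroup $W$ of $U$ has a finite set $\lnorm(U)^W$ of fixed points in $\lnorm(U)$.
\item If $\lnorm(U)$ is infinite, then $U$ is a branch group.
\end{enumerate}
\end{thm}

\subsection{Pro-subnormal subgroups}

\begin{defn}
Let $U$ be a profinite group. A closed subgroup $H$ is \textbf{pro-subnormal}, written $H\psn U$, if $HW/W$ is subnormal in $U/W$ for every open normal subgroup $W$ of $U$.

The \textbf{Mel'nikov subgroup} $\M(U)$ is the intersection of the maximal open normal subgroups of $U$. Put $\M^0(U)=U$ and $\M^{n+1}(U)=\M(\M^n(U))$.

We say $U$ is \textbf{Fitting-free} if it has no nontrivial closed normal pronilpotent subgroup; equivalently, it has no nontrivial closed normal pro-$p$ subgroup for any $p$.
\end{defn}

Recall that $U/\M(U)$ is a direct product of finite simple groups \cite[Lemma~8.2.2]{RZ}.

\begin{lem}\label{lem:psn}
Let $U$ be a profinite group and let $H\psn U$.
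\begin{enumerate}[(i)]
\item If $K\psn H$, then $K\psn U$. If $K$ is closed and $H\le K\le U$, then $H\psn K$.
\item If $H\M(U)=U$, then $H=U$.
\item We have $\M^n(H)\psn\M^n(U)$ for all $n$.
\item Every open normal subgroup of $U$ of index at most $n$ contains $\M^n(U)$. Hence $\bigcap_n\M^n(U)=\triv$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is checked in the finite quotients of $U$. If $H\ne U$, then $H$ has proper subnormal image in some finite quotient, so $H$ lies in a maximal open normal subgroup. This gives (ii). The image of $H$ in a finite simple quotient of $U$ is trivial or full, so $\M(H)\le\M(U)$. Now (iii) follows from (i) by induction. For (iv), apply (iii) along a composition series of the finite quotient.
\end{proof}

We will use part (i) without comment. For small subgroups of a \tdlc group, pro-subnormality does not depend on the ambient compact open subgroup.

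\begin{lem}\label{lem:common}
Let $U$ and $U'$ be compact open subgroups of a \tdlc group. Then there is an open subgroup $D$ that is subnormal in both $U$ and $U'$. For a closed subgroup $H\le D$, we have $H\psn U$ if and only if $H\psn U'$.
\end{lem}

\begin{proof}
Let $C$ and $C'$ be the cores of $U\cap U'$ in $U$ and in $U'$. Then $D=C\cap C'$ is normal in both $C$ and $C'$. Each of the two conditions on $H$ is equivalent to $H\psn D$.
\end{proof}

\section{Subnormal supplements}

Write $\gamma_\infty(Q)$ for the last term of the lower central series of a finite group $Q$. Choosing a normal subgroup that is minimal subject to covering a given section, as we do next, is a familiar device; compare the narrow subgroups of \cite{ReidInv}.

\begin{lem}\label{lem:finite}
Let $Y$ be a finite group and let $W\unlhd Y$. Let $N\unlhd Y$ be minimal subject to $NW/W=\gamma_\infty(Y/W)$. Then $N$ is contained in every subnormal subgroup $H$ of $Y$ such that $HW=Y$.
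\end{lem}

\begin{proof}
We start with three observations.
\begin{enumerate}[(a)]
\item \emph{We have $[N,Y]=N$.} Indeed, $[N,Y]$ has the same image in $Y/W$ as $N$.

\item \emph{If $N/M$ is a chief factor of $Y$, then $W$ centralizes $N/M$.} By minimality, $M(N\cap W)\ne N$. Hence $[N,W]\le N\cap W\le M$.

\item \emph{If $H$ is any subnormal subgroup of $Y$ and $p$ is a prime, then every composition factor $B$ of the permutation module $\bF_p[Y/H]$ has a nonzero $H$-fixed vector.} We use induction on the length of a subnormal series, the case $H=Y$ being clear. Let $Y_1\unlhd Y$ be the last proper term of the series. Then $B$ is a composition factor of $\mathrm{Ind}_{Y_1}^YB_1$ for some composition factor $B_1$ of $\bF_p[Y_1/H]$. As a $Y_1$-module, $\mathrm{Ind}_{Y_1}^YB_1$ is a direct sum of conjugates of $B_1$. So $B$ has a $Y_1$-submodule isomorphic to a conjugate of $B_1$. Translating by an element of $Y$, we obtain one isomorphic to $B_1$ itself, and the inductive hypothesis applies.
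\end{enumerate}

Now let $H$ be subnormal with $HW=Y$, and suppose that $N\not\le H$. Then $H$ is a proper subnormal subgroup of $HN$, so it lies in a maximal normal subgroup $P$ of $HN$. Put $M_0=N\cap P$. The group $N/M_0\cong HN/P$ is simple, and $[N,H]\le M_0$.

Suppose $N/M_0$ is nonabelian, and let $M$ be the core of $M_0$ in $Y$. Then $N/M$ is a direct product of nonabelian simple groups permuted transitively by $Y$, so it is a chief factor. By (b), $[N,W]\le M_0$. Thus $Y=HW$ normalizes $M_0$ and centralizes $N/M_0$. Since $N\le Y$, this is absurd.

So $M_0$ is the kernel of a nonzero $H$-invariant homomorphism $\chi:N\to\bF_p$ for some prime $p$. The $Y$-submodule of $\mathrm{Hom}(N,\bF_p)$ generated by $\chi$ is a quotient of $\bF_p[Y/H]$. Choose a simple submodule $B$ of it, and put $M=\bigcap_{\beta\in B}\ker\beta$. Then $N/M$ is dual to $B$, so it is a chief factor of $Y$. By (b), $W$ acts trivially on $B$, and by (c), $H$ fixes a nonzero vector of $B$. Hence $B$ is the trivial module and $[N,Y]\le M<N$. This contradicts (a).
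\end{proof}

\begin{prop}\label{prop:supp}
Let $Y$ be a profinite group with an open normal subgroup $W$, and put
\[
N(Y,W)=\bigcap\{H\mid H\psn Y,\ HW=Y\}.
\]
Then $N(Y,W)$ is a closed normal subgroup of $Y$ whose image in $Y/W$ contains $\gamma_\infty(Y/W)$.
\end{prop}

\begin{proof}
Only the last assertion needs proof. For each open normal subgroup $O$ of $Y$ inside $W$, let $N_O$ be the intersection of the subnormal subgroups $H\ge O$ with $HW=Y$. By Lemma~\ref{lem:finite} applied to $Y/O$, the group $N_O$ meets every coset of $W$ that belongs to $\gamma_\infty(Y/W)$. The groups $N_O$ form a filtering family. Its intersection is $N(Y,W)$, since $H=\bigcap_OHO$ for every closed subgroup $H$. By compactness, $N(Y,W)$ meets each of these cosets as well.
\end{proof}

A pro-subnormal subgroup need not be locally normal. In a Fitting-free group, however, it contains a locally normal subgroup that depends only on its image in a finite quotient.

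\begin{prop}\label{prop:finitelist}
Let $U$ be a Fitting-free profinite group and let $V$ be an open subgroup. Then there is a finite set $\mc N$ of nontrivial, locally normal, pro-subnormal subgroups of $U$ with the following property: if $H\psn U$ and $H\not\le V$, then $H$ contains a member of $\mc N$, and $H$ is not pronilpotent.
\end{prop}

\begin{proof}
For each open normal subgroup $W$ of $U$, let $F_W/W$ be the Fitting subgroup of $U/W$. The groups $F_W$ form a filtering family. Its intersection is normal and pronilpotent, hence trivial. By compactness we can fix $W$ with $F_W\le V$.

Let $\mc N$ consist of the groups $N(Y,W)$, where $Y/W$ ranges over the subnormal subgroups of $U/W$ that are not nilpotent. By Proposition~\ref{prop:supp}, each $N(Y,W)$ is nontrivial and is normal in the open subnormal subgroup $Y$. Suppose $H\psn U$ and $H\not\le V$. Nilpotent subnormal subgroups of a finite group lie in its Fitting subgroup, so $HW/W$ is not nilpotent. Hence $N(HW,W)\in\mc N$, and this group lies in $H$ by definition.
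\end{proof}

\begin{cor}\label{cor:infinite}
Let $U$ be a Fitting-free profinite group with $\QZ(U)=\triv$, and let $H\psn U$ be nontrivial. Then $H$ is infinite and Fitting-free, and $\M(H)\ne\triv$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:finitelist} with $V$ arbitrarily small. It shows that no nontrivial pro-subnormal subgroup of $U$ is pronilpotent, so $H$ is Fitting-free. It also shows that each nontrivial pro-subnormal subgroup contains a nontrivial locally normal subgroup, and so is infinite because $\QZ(U)=\triv$. If $\M(H)$ were trivial, then $H$ would have a finite simple direct factor, which would be pro-subnormal in $U$.
\end{proof}

\section{Contracting locally normal subgroups}

\subsection{Compactly generated groups}

We now use compact generation to move an arbitrary pro-subnormal subgroup into the range of Proposition~\ref{prop:finitelist}. Part (i) of the next theorem is modelled on a result about the centralizer lattice, \cite[Proposition~6.14]{CRW2}. Here no commuting subgroups are assumed to exist.

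\begin{thm}\label{thm:general}
Let $G$ be a compactly generated \tdlc group. Let $U$ be a nontrivial Fitting-free compact open subgroup with trivial core in $G$, and suppose that $\QZ(U)=\triv$. Then there is a finite set $\mc N$ of infinite, locally normal, pro-subnormal subgroups of $U$ such that:
\begin{enumerate}[(i)]
\item for every nontrivial $H\psn U$, there are $N\in\mc N$ and $g\in G$ with $gNg\inv\psn H$;
\item there are $N\in\mc N$ and $g\in G$ with $gNg\inv\psn\M(N)$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a finite symmetric set $\Sigma$ with $G=\grp{U,\Sigma}$. Apply Lemma~\ref{lem:common} to $U$ and $s\inv Us$ for each $s\in\Sigma$. We obtain an open subgroup $V$ of $U$ such that
\[
H\psn U\text{ and }H\le V\quad\Longrightarrow\quad sHs\inv\psn U\text{ for all }s\in\Sigma.
\]
Let $\mc N$ be the set given by Proposition~\ref{prop:finitelist} for this $V$. Its members are infinite by Corollary~\ref{cor:infinite}.

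Given a nontrivial $H\psn U$, let $\mc C$ be the set of $G$-conjugates of $H$ that are pro-subnormal subgroups of $U$. If every member of $\mc C$ lay in $V$, then $\mc C$ would be closed under conjugation by $U$ and by $\Sigma$. It would then be the whole conjugacy class, and $H$ would lie in the core of $U$. So there is $g\in G$ with $g\inv Hg\psn U$ and $g\inv Hg\not\le V$. This conjugate contains some $N\in\mc N$, necessarily as a pro-subnormal subgroup. This proves (i).

For $N,N'\in\mc N$, write $N\to N'$ if some conjugate of $N'$ is pro-subnormal in $\M(N)$. This relation is transitive. By (i) and Corollary~\ref{cor:infinite}, the finite set $\mc N$ is nonempty and each member has a successor. Hence $N\to N$ for some $N$, which proves (ii).
\end{proof}

\begin{lem}\label{lem:index}
Let $N$ be an infinite Fitting-free profinite group, and let $\phi$ be a continuous injective endomorphism with $\phi(N)\psn\M(N)$. Then $\bigcap_n\phi^n(N)=\triv$, and $\phi(N)$ has infinite index in $N$.
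\end{lem}

\begin{proof}
Put $M_j=\M^j(N)$. By Lemma~\ref{lem:psn}(iii), $\phi(M_j)=\M^j(\phi(N))\le M_{j+1}$. Thus $\phi^n(N)\le M_n$, and the first assertion follows from Lemma~\ref{lem:psn}(iv).

Suppose that $m=|N:\phi(N)|$ is finite. Then
\[
|N:M_{j+1}|\le|N:\phi(M_j)|=m\,|N:M_j|.
\]
By induction each $M_j$ is open, and $|M_j:M_{j+1}|\le m$. The centralizer of $M_j/M_{j+1}$ in $N$ is therefore an open normal subgroup of index at most $m!$, so it contains $M_{m!}$. Hence $(M_j)_{j\ge m!}$ is a central series of open subgroups of $M_{m!}$ with trivial intersection. So $M_{m!}$ is an open normal pronilpotent subgroup of $N$, a contradiction.
\end{proof}

\subsection{Topologically simple groups}\label{sec:simple}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U$ be a compact open subgroup of $G$. By Theorem~\ref{thm:CRW}, $U$ is Fitting-free and has trivial quasi-centre. So Theorem~\ref{thm:general} provides a set $\mc N=\{N_1,\dots,N_t\}$. We first replace this set by a single subgroup.

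Let $K$ and $K'$ be nontrivial closed locally normal subgroups. Some conjugate of $K'$ meets $K$ nontrivially: otherwise, by Theorem~\ref{thm:CRW}(ii), $K$ would centralize a dense subgroup of $G$ and so lie in $\QZ(G)$. Hence there are $h_1=1,h_2,\dots,h_t\in G$ such that the locally normal subgroup
\[
N_0=\bigcap_{i=1}^th_iN_ih_i\inv
\]
is nontrivial, and therefore nondiscrete. Let $O$ be a compact open subgroup that normalizes $N_0$, let $O'$ be an open normal subgroup of $O$, and put $N=N_0\cap O'$. Then $N$ is infinite and normal in $O$. If $O'$ is small enough, Lemma~\ref{lem:common} gives $N\psn h_iUh_i\inv$ for every $i$. Thus $N\psn U$, and $h_i\inv Nh_i\psn N_i$ for every $i$. By Theorem~\ref{thm:general}(i), every nontrivial $H\psn U$ has a pro-subnormal subgroup conjugate to $N$.

Given a nontrivial closed locally normal subgroup $L$, choose an open normal subgroup $W$ of $U$ that normalizes $L$. Then $H=L\cap W$ is nontrivial and pro-subnormal in $U$, which proves (i). For (ii), take $H=\M(N)$ and apply Corollary~\ref{cor:infinite} and Lemma~\ref{lem:index}.

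We now have $0<g[N]<[N]$ in $\lnorm(G)$. Together with (i), this shows that there is no minimal nonzero element. It also shows that the kernel of the action on $\lnorm(G)$ is proper. The kernel is closed, because point stabilizers are open, so it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hji}]
In both cases $\lnorm(G)$ has a minimal nonzero element, so $G$ has an open pro-$p$ subgroup $U$ by Theorem~\ref{thm:main}. Suppose $G$ is locally \hji; we may take $U$ to be just infinite. As $\QZ(G)=\triv$, the group $U$ is not abelian, so $\overline{[U,U]}$ is open. Hence the Frattini subgroup of $U$ is open, and $U$ is topologically finitely generated. The same then holds for every compact open subgroup, and $G$ is abstractly simple by Theorem~\ref{thm:CRW}(iv).
\end{proof}

\subsection{Just infinite groups}\label{sec:ji}

To construct simple groups we use a theorem of Garrido--Reid on piecewise full groups.

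\begin{thm}[{\cite[Corollary~1.12]{GR}}]\label{thm:GR}
Let $U$ be a profinite branch group. Suppose $U$ is locally isomorphic to a compactly generated \tdlc group that has a compact open subgroup with trivial core and has no nontrivial discrete normal subgroup. Then $U$ is locally isomorphic to a group in $\ms S$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:ji}]
A nontrivial closed normal pro-$p$ subgroup of $U$ would be open, so $U$ is Fitting-free. In particular $U$ is not virtually abelian, and Theorem~\ref{thm:wilson} applies. Put $L=\ms L(U)$, identify $\lnorm(L)$ with $\lnorm(U)$, and write $\sim$ for commensurability. We will use the following observation twice.
\begin{itemize}
\item[$(*)$] If $U\le E\le L$ and the core $C$ of $U$ in $E$ is nontrivial, then $E$ has arbitrarily small compact open normal subgroups.
\end{itemize}
Indeed, the groups $\M^n(C)$ are normal in $E$ and have trivial intersection. They are nontrivial by Corollary~\ref{cor:infinite}, and hence open because $U$ is just infinite.

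Clearly (i) implies (ii).

Suppose (ii) holds, witnessed by a group $G$. Let $\pi:G\to L$ be a continuous open homomorphism with discrete kernel. The group $E=\grp{\pi(G),U}$ is compactly generated, and we claim that $U$ has trivial core in $E$. Choose a compact generating set $\Sigma$ of $G$, a compact open subgroup $O$ on which $\pi$ is injective, and an open subgroup $O'\le O$ with $sO's\inv\le O$ for all $s\in\Sigma$. If the claim fails, then by $(*)$ there is an open subgroup $B\le O'$ such that $\pi(B)$ is normal in $E$. For $s\in\Sigma$, the subgroups $B$ and $sBs\inv$ of $O$ have the same image under $\pi$, so they are equal. Thus $B$ is normal in $G$, contrary to (ii).

Theorem~\ref{thm:general}, Corollary~\ref{cor:infinite} and Lemma~\ref{lem:index} now give a closed locally normal subgroup $N$ of $U$ and $g\in E$ with $0<g[N]<[N]$. Choose an open normal subgroup $W$ of $U$ that fixes both $[N]$ and $g[N]$. Then $\lnorm(U)^W$ is a finite Boolean algebra, with $n$ atoms say. An element of $\lnorm(U)$ fixed by $U$ has a representative normal in $U$, namely the intersection of the finitely many conjugates of any representative. So such an element is $0$ or $\infty$, and it follows that $U$ permutes the $n$ atoms transitively. Let $K\le U$ represent one of them. By Theorem~\ref{thm:wilson}(i),
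\[
U\sim K^n,\qquad N\sim K^b,\qquad gNg\inv\sim K^a
\]
for some $1\le a<b\le n$. Hence $K^a\sim K^b$, and so $K^m\sim K^{m+b-a}$ for all $m\ge a$. Applying this $n$ times gives $U\sim K^{n+n(b-a)}\sim U^{1+b-a}$. Thus (ii) implies (iii).

Finally, suppose $U\sim U^d$ with $d\ge2$. Then $U^{d-1}\sim U^{2d-2}$ and $U\sim U^{2d-1}$. Compare the two factorizations
\[
U^{2d-1}=U^d\times U^{d-1}=U\times U^{2d-2}.
\]
There is an isomorphism between open subgroups of $U^{2d-1}$ that carries an open subgroup of the product of the first $d$ factors onto an open subgroup of the first factor. Hence there are $g\in L$ and $\alpha\in\lnorm(U)$ with $g\alpha<\alpha$. The elements $g^n\alpha$ are all distinct, so $U$ is a branch group by Theorem~\ref{thm:wilson}(iii).

Put $E=\grp{U,g}$. If $U$ had nontrivial core in $E$, then by $(*)$ some open subgroup of $U$ would be normal in $E$ and fix $\alpha$. It would then fix every $g^n\alpha$, contrary to Theorem~\ref{thm:wilson}(ii). So $U$ has trivial core in $E$. Also $E$ has no nontrivial discrete normal subgroup, since $\QZ(E)=\triv$. Now (i) follows from Theorem~\ref{thm:GR}.
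\end{proof}

\subsection{Boundary-transitive actions on trees}\label{sec:trees}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
By \cite[Lemma~3.1.1 and Proposition~3.1.2]{BM}, $G$ has a closed normal subgroup $S\in\ms S$ that is $2$-transitive on $\partial T$, and each vertex stabilizer $S_v$ is transitive on $\partial T$. In particular, open subgroups of $S$ have open orbits on $\partial T$.

Suppose $S$ is not locally pro-$p$, and take $N$ and $g$ as in Theorem~\ref{thm:main}. For each vertex $v$ we have $g^nNg^{-n}\le S_v$ for all large $n$; that is, $N$ fixes $g^{-n}v$. As $N$ is nontrivial, $g$ cannot have finite orbits on the vertices. So $g$ is a translation, and $N$ fixes its repelling end $\xi$. Then $N$ fixes every point of the orbit of $\xi$ under the normalizer of $N$. This orbit is open, and all degrees are at least $3$, so $N$ fixes some half-tree $T'$ pointwise.

Let $T''$ be any half-tree. By $2$-transitivity, some conjugate $h$ of $g$ has its attracting end in $\partial T'$ and its repelling end outside $\partial T''$. For large $n$ we have $h^nT''\subseteq T'$, so $h^{-n}Nh^n$ fixes $T''$ pointwise. Thus $G$ is micro-supported, contrary to hypothesis.

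So $S$ is locally pro-$p$ for some prime $p$, and the indices of open subgroups of $S_v$ have bounded $p'$-part. If $v$ has degree $d_0$, then $S_v$ is transitive on the $d_0((d_0-1)(d_1-1))^n$ vertices at distance $2n+1$ from $v$. Hence $(d_0-1)(d_1-1)$ is a power of $p$.

It remains to pass from $S$ to $G$. Choose an open subgroup $U$ of $G_v$ such that $K=U\cap S$ is pro-$p$. Let $\Sigma$ be a compact symmetric generating set for $S$, and let $V$ be an open normal subgroup of $U$ with $sVs\inv\le U$ for all $s\in\Sigma$. For $x\in V$ and $s\in\Sigma$ we have $x\inv sxs\inv\in U\cap S$, so $sVs\inv\le VK$. Let $R$ be the closed subgroup generated by the pro-$q$ subgroups of $V$ for all primes $q\ne p$. Since $VK/V$ is a $p$-group, every such pro-$q$ subgroup of $VK$ lies in $V$. Hence $S$ normalizes $R$. The subtree fixed by $R$ then contains the orbit $Sv$, so it is all of $T$. Thus $R=\triv$ and $V$ is pro-$p$.
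\end{proof}

\section{Nonabelian composition factors}

\subsection{A commensurated set}\label{sec:walls}

In a finite group, the nonabelian composition factors correspond to the perfect subnormal subgroups with a unique maximal normal subgroup; this goes back to Wielandt \cite{Wielandt}. We use a profinite version of the correspondence to make a \tdlc group act on the nonabelian composition factors of its compact open subgroups.

\begin{defn}
For a profinite group $U$, let $\mc H(U)$ be the set of subgroups $H\psn U$ such that $H/\M(H)$ is a nonabelian finite simple group.
\end{defn}

If $D\psn U$, then $\mc H(D)=\{H\in\mc H(U)\mid H\le D\}$.

\begin{lem}\label{lem:head}
Let $Y$ be a profinite group and let $W$ be a maximal open normal subgroup. Then $\mc H(Y)\setminus\mc H(W)$ has exactly one element if $Y/W$ is nonabelian, and is empty otherwise. Consequently $\mc H(Y)\setminus\mc H(D)$ is finite for every open subnormal subgroup $D$ of $Y$.
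\end{lem}

\begin{proof}
If $H\in\mc H(Y)\setminus\mc H(W)$, then $HW=Y$ and $H/(H\cap W)\cong Y/W$. So $H\cap W=\M(H)$, and $Y/W$ is nonabelian.

Suppose that $Y/W$ is nonabelian and put $N=N(Y,W)$. By Proposition~\ref{prop:supp}, $NW=Y$. A proper open normal subgroup $P$ of $N$ is pro-subnormal in $Y$ and does not contain $N$. Hence $PW\ne Y$, and so $P\le W$. It follows that $\M(N)=N\cap W$ and $N\in\mc H(Y)\setminus\mc H(W)$. Any $H$ in this set contains $N$ and satisfies $H=N(H\cap W)=N\M(H)$, so $H=N$ by Lemma~\ref{lem:psn}(ii).

The last assertion follows by induction along a composition series from $D$ to $Y$.
\end{proof}

For a \tdlc group $G$, let $X_G$ be the union of the sets $\mc H(U)$ over all compact open subgroups $U$ of $G$. The group $G$ acts on $X_G$ by conjugation. The following is a sharper form of Theorem~\ref{thm:T}.

\begin{thm}\label{thm:walls}
Let $G$ be a \tdlc group, let $U$ be a compact open subgroup and put $A=\mc H(U)$. Then $G$ acts on $X_G$ with open point stabilizers, and $A$ is a $U$-invariant commensurated subset. The following are equivalent:
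\begin{enumerate}[(i)]
\item the function $\ell(g)=|A\triangle gA|$ is bounded;
\item $G$ has a compact normal subgroup $K$ such that $G/K$ is locally prosoluble.
\end{enumerate}
\end{thm}

\begin{proof}
Let $U'$ be any compact open subgroup and let $H\in\mc H(U')$. Some open normal subgroup $D$ of $U'$ does not contain $H$, and $U'$ permutes the finite set $\mc H(U')\setminus\mc H(D)$. So the normalizer of $H$ in $U'$ is closed and of finite index, hence open. By Lemmas~\ref{lem:common} and~\ref{lem:head}, the set $A\triangle\mc H(U')$ is finite. Since $gA=\mc H(gUg\inv)$, it follows that $A$ is $U$-invariant and commensurated.

Suppose (ii) holds. Choose a compact open subgroup $U'\ge K$ such that $U'/K$ is prosoluble. A member of $\mc H(U')$ has no nontrivial prosoluble quotient, so it lies in $K$. Thus $\mc H(U')=\mc H(K)$ is $G$-invariant, and $\ell\le2|A\triangle\mc H(U')|$.

Now suppose (i) holds. The group $G$ acts isometrically on the affine Hilbert space $1_A+\ell^2(X_G)$ of real functions on $X_G$, and the orbit of $1_A$ is bounded. The circumcentre $f$ of this orbit is $G$-invariant. Hence the set $A'=\{x\mid f(x)>1/2\}$ is $G$-invariant, and $A\triangle A'$ is finite.

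Let $\Omega\subseteq G$ be the union of the subgroups belonging to $A'$, and put $K=\overline{\grp{\Omega}}$. Since $\Omega$ is invariant under conjugation, $K$ is normal in $G$. We show that $K$ is compact, by the argument of Dietzmann's lemma. Let $K_0\le U$ be the closed subgroup generated by the members of $A'\cap A$, and write $A'\setminus A=\{H_1,\dots,H_r\}$. Given $w\in\grp{\Omega}$, write
\[
wK_0=y_1y_2\cdots y_nK_0,\qquad y_i\in\Omega,
\]
with $n$ as small as possible. Any factor $y_i$ can be moved to another position in the product, at the cost of replacing the factors that it passes by conjugates, which again lie in $\Omega$. So no $y_i$ lies in $K_0$, since we could move it to the right-hand end and delete it. Likewise no two factors lie in the same $H_j$, since we could bring them together and merge them. Therefore $n\le r$ and
\[
\grp{\Omega}\subseteq(\triv\cup H_1\cup\dots\cup H_r)^rK_0.
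\]
The set on the right is compact, so $K$ is compact.

Choose an open normal subgroup $V$ of $U$ that contains no member of the finite set $A\setminus A'$. Then $\mc H(V)\subseteq A'$, so every member of $\mc H(V)$ lies in $V\cap K$. Suppose $V/(V\cap K)$ is not prosoluble. Then $V$ has open subnormal subgroups $W\unlhd Y$ containing $V\cap K$ such that $Y/W$ is nonabelian simple. By Lemma~\ref{lem:head}, some member of $\mc H(Y)\subseteq\mc H(V)$ does not lie in $W$, a contradiction. Hence $VK/K$ is an open prosoluble subgroup of $G/K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
Property~FW gives condition (i) of Theorem~\ref{thm:walls}, and hence condition (ii). If $G\in\ms S$, then $K$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
Let $G$ be the closure of the image of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)$, with the permutation topology. This is a \tdlc group, and $\Lambda$ is the preimage of a compact open subgroup $U$. The function $\ell$ of Theorem~\ref{thm:walls} is bounded on the image of $\Gamma$ by property~FW. It is constant on cosets $gU$, so it is bounded on $G$. Hence there are a compact normal subgroup $K$ and a compact open subgroup $U'\ge K$ such that $U'/K$ is prosoluble. Let $\Lambda'$ be the preimage of $U'$ in $\Gamma$. Then $\Lambda'$ is commensurate with $\Lambda$, and it acts on $\Gamma/\Lambda'\cong G/U'$ through $U'/K$, with finite orbits.
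\end{proof}

\subsection{Groups whose proper open subgroups are compact}\label{sec:HM}

Let $G=\grp{U,\Sigma}$, where $U$ is a compact open subgroup and $\Sigma$ is finite and symmetric. The associated \textbf{Cayley--Abels graph} has vertex set $G/U$ and edges $\{gU,gsU\}$ for $g\in G$ and $s\in\Sigma$. It is connected and locally finite. We use Abels' version of Stallings' theorem \cite{Abels} (see also \cite{KM}): if this graph has more than one end, then $G$ is a nontrivial amalgamated product or an HNN extension over a compact open subgroup.

\begin{proof}[Proof of Theorem~\ref{thm:HM}]
Suppose $G$ is not locally prosoluble. Take $U$ and $\Sigma$ as above and put $A=\mc H(U)$. By Theorem~\ref{thm:walls}, $|A\triangle gA|$ is unbounded. Only finitely many $G$-orbits in $X_G$ meet $\bigcup_{s\in\Sigma}(A\triangle sA)$, and the intersection of $A$ with any other orbit is $G$-invariant. So there is an orbit $Z=Gx$ such that $|(A\triangle gA)\cap Z|$ is unbounded. Then $Z\cap A$ and $Z\setminus A$ are both infinite. In particular the open subgroup $G_x$ is proper, hence compact.

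Let $B=\{gU\mid g\inv x\in A\}$. Since $U$ has finite orbits on $Z$, both $B$ and its complement in $G/U$ are infinite. An edge $\{gU,gsU\}$ has exactly one endpoint in $B$ if and only if $g\inv x\in A\triangle sA$. This confines $g$ to finitely many cosets of the compact group $G_x$, so there are only finitely many such edges. Thus the Cayley--Abels graph has more than one end.

An HNN extension over an open subgroup has a noncompact open subgroup of index $2$. So $G=P*_CQ$, where $C$ is compact and open and is properly contained in both $P$ and $Q$. The subgroups $P$ and $Q$ are open and proper, hence compact. If $C<P'<P$, then $\grp{P',Q}=P'*_CQ$ would be a proper noncompact open subgroup. So $C$ is maximal in $P$, and likewise in $Q$. The Bass--Serre tree is therefore locally finite, and $G$ acts on it continuously, properly, edge-transitively and locally primitively. The kernel of the action is a compact normal subgroup, so it is trivial.
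\end{proof}

\end{document}
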